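\documentclass[reqno,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dm}{\,\mathrm d\mathfrak m}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfP}{\mathsf P}
\newcommand{\BE}{\mathsf{BE}}
\newcommand{\RCD}{\mathsf{RCD}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
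\DeclareMathOperator{\supp}{supp}

\title{On the Bakry-\'Emery condition under $L^1$ Ricci bounds and the $\RCD^*(K,N)$ property of Geroch-Traschen metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the weak Bochner inequality holds on a closed weighted manifold up to an error controlled by the $L^1$ norm of the part of the Ricci tensor below $K$. Under a uniform Sobolev inequality, spectral limits along which this norm vanishes are $\RCD^*(K,N)$ spaces.

From a local form of the estimate we deduce that a complete, possibly discontinuous Riemannian metric of class $W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$ with a distributional lower Ricci bound defines an $\RCD^*(K,N)$ space, and we prove a converse.
\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{\em Distributional and synthetic Ricci bounds.}
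For a non-smooth Riemannian metric $g$, the inequality $\Ric\ge Kg$ can be read in two ways. One can differentiate $g$ in the sense of distributions, or one can ask that the associated metric measure space satisfy the $\RCD^*(K,N)$ condition. The first reading can be checked by a local computation. The second brings with it the comparison, rigidity and structure theorems.

The natural class for the distributional curvature was singled out by \textsc{Geroch} and \textsc{Traschen} \cite{GT}, see also \cite{LM}:
\begin{equation}\label{eq:GT}
g\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc},\qquad g^{-1}\in L^\infty_{\rm loc}.
\end{equation}
The two notions were first compared by \textsc{Kunzinger, Oberguggenberger} and \textsc{Vickers} \cite{KOV} for $C^1$ and $C^{1,1}$ metrics. \textsc{Mondino} and \textsc{Ryborz} \cite{MR} proved their equivalence for \emph{continuous} metrics and weights of class $W^{1,2}_{\rm loc}$, under a volume growth condition. To our knowledge the full class \eqref{eq:GT} has remained open. In that class the distance need not determine the energy, and the metric measure space may fail to be infinitesimally Hilbertian \cite{Ry}. The recent $\RCD$ results of \textsc{Antonelli-Sz\'ekelyhidi} \cite{AS} and \textsc{Guo-Song-Sturm} \cite{GSS} concern metrics that are smooth off a closed set, whereas a metric in \eqref{eq:GT} need not be smooth anywhere.

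Our main goal is to settle this problem. Theorem~\ref{thm:GT} states that for a complete metric in the class \eqref{eq:GT}, and any weight of the same regularity,
\begin{equation}\label{eq:equiv}
\Ric_N\ge Kg\ \text{in distributions}\iff
\begin{cases}(M,\sfd_g,\mm)\text{ is }\RCD^*(K,N),\\ \text{and its Cheeger energy is }\int|\nabla f|_g^2\dm .\end{cases}
\end{equation}
Neither continuity nor volume growth is assumed.

\paragraph{\em The case of $L^1$ bounds.}
Mollifying a metric in \eqref{eq:GT} preserves a lower Ricci bound only up to an error that is small in $L^1$. This is far below the range of the existing theory of integral bounds. In dimension $n$, that theory requires the defect $e$ in the inequality $\Ric\ge(K-e)g$ to be small in $L^p$ with $p>n/2$ \cite{Ga,PW,Au}, or in a Kato norm. Under these hypotheses the limit spaces were shown to have synthetic Ricci bounds by \textsc{Ketterer} \cite{Ke} and by \textsc{Carron, Mondello} and \textsc{Tewodrose} \cite{CMT}.

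We show that the exponent $1$ suffices for the Bakry-\'Emery condition. Let $M$ be a closed weighted manifold of unit mass with $\int e\dm\le\eps$, and write $\Gamma_2(v)=\frac12\Delta|\nabla v|^2-\la\nabla v,\nabla\Delta v\ra$. Then for $\varphi\ge0$ (Theorem~\ref{thm:almost})
\begin{equation}\label{eq:almost}
\int\varphi\,\Gamma_2(v)\dm\ \ge\ \int\varphi\Big(K|\nabla v|^2+\frac1N(\Delta v)^2\Big)\dm-\frac{C}{|\log\eps|}.
\end{equation}
The constant depends only on $K$ and on the sup norms of $v,\Delta v,\varphi,\Delta\varphi$. It does not depend on the dimension or on the geometry. If a uniform Sobolev inequality holds and $\eps\to0$, a subsequence converges spectrally to a compact $\RCD^*(K,N)$ space (Theorem~\ref{thm:limit}). No exponent below $1$ would do (Remark~\ref{rem:sharp}).

\paragraph{\em Gradient interpolation and bounded fluxes.}
Our starting point is the proof of the Local-to-Global property by \textsc{Ambrosio, Mondino} and \textsc{Savar\'e} \cite{AMS}. They observe that the weak Bochner inequality produces extra regularity of the gradient: a Sobolev bound, and an $L^4$ bound obtained by interpolation with the sup norm of the function. This regularity absorbs the errors made by cutoff functions. We use the same two estimates, but we cut off in the gradient variable.

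Since $\int e|\nabla v|^2\dm$ is not controlled, these estimates cannot be applied to $v$. We therefore replace $v$ by the minimizer $u$ of an energy that is quadratic for slopes below $L$ and essentially linear above. The flux of $u$ is essentially bounded by $L$, so the curvature error is of order $L^2\eps$. The two estimates then show that the set where the slope of $u$ exceeds $L$ has small capacity, and this forces $u$ to be close to $v$.

Several other ingredients are classical. The truncated integrand is that of \textsc{Huber} \cite{Hu}. Applying the Bochner identity to the flux of a quasilinear equation is a known device, see \cite{CiM}. The smoothing of $g$ rests on the commutator lemma of Friedrichs in the form of \cite{DL}, and the limit space is built from eigenfunctions as in \cite{BBG,KK}.

\paragraph{\em Plan of the paper.}
Section~\ref{sec:prel} collects the results we quote and the Bochner identity for vector fields. Section~\ref{sec:trunc} contains the estimates for the truncated problem. In Section~\ref{sec:L1} we apply them to closed manifolds and their limits. In Section~\ref{sec:GT} we apply them in charts and prove \eqref{eq:equiv}; that section is independent of Section~\ref{sec:L1}.

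\section{Notation, preliminaries and the Bochner identity}\label{sec:prel}

Throughout, $K\in\R$ and $N\in[1,\infty]$, with $1/\infty=0$ and $\RCD^*(K,\infty)=\RCD(K,\infty)$.

\paragraph{\em Dirichlet forms.}
Let $X$ be a Polish space with a $\sigma$-finite Borel measure $\mm$ of full support. Let $\cE$ be a strongly local symmetric Dirichlet form on $L^2(\mm)$, with domain $\V$, carr\'e du champ $\Gamma$, generator $\Delta$ and semigroup $\sfP_t$. We set
\[
D_\V(\Delta)=\{f\in\V:\Delta f\in\V\},\qquad D_{L^\infty}(\Delta)=\{f\in\V\cap L^\infty:\Delta f\in L^2\cap L^\infty\}.
\]
The condition $\BE(K,N)$ means that
\begin{equation}\label{eq:BE}
\int\Big(\frac12\Gamma(v)\Delta\varphi-\varphi\,\Gamma(v,\Delta v)\Big)\dm\ge\int\varphi\Big(K\Gamma(v)+\frac1N(\Delta v)^2\Big)\dm
\end{equation}
for all $v\in D_\V(\Delta)$ and all nonnegative $\varphi\in D_{L^\infty}(\Delta)$. It suffices to check this for $v\in D_\V(\Delta)\cap D_{L^\infty}(\Delta)$ \cite[Lemma 4.2]{AMS}. It implies \cite[Corollary 2.3]{AGS}
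\begin{equation}\label{eq:grad}
\Gamma(\sfP_tf)\le \mathrm e^{-2Kt}\sfP_t\Gamma(f)\qquad\text{for every }f\in\V .
\end{equation}
Neither of these two facts uses conservation of mass. The intrinsic distance is
\[
\sfd_\cE(x,y)=\sup\{f(x)-f(y):f\in\V\cap C(X),\ \Gamma(f)\le1\}.
\]
We normalize the Cheeger energy of a metric measure space as $\int|\mathrm Df|_w^2\dm$.

\begin{theorem}[$\BE$ and $\RCD^*$, \cite{AGS,EKS,AMS2}]\label{thm:quote}
Assume that $\sfP_t$ preserves mass, that $\sfd_\cE$ is a complete distance inducing the topology of $X$, that balls have finite measure, and that every $f\in\V$ with $\Gamma(f)\le1$ has a continuous representative. If $\cE$ satisfies $\BE(K,N)$, then $(X,\sfd_\cE,\mm)$ is an $\RCD^*(K,N)$ space with Cheeger energy $\cE$.

Conversely, the Cheeger energy of an $\RCD^*(K,N)$ space satisfies $\BE(K,N)$.
\end{theorem}

In an $\RCD^*(K,N)$ space the Bochner inequality also holds in the form \cite[Corollary 4.3]{AMS}
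\begin{equation}\label{eq:BE2}
\int\Big(\frac12\Gamma(v)\Delta\varphi+\Delta v\,\Gamma(v,\varphi)+\varphi(\Delta v)^2\Big)\dm\ge\int\varphi\Big(K\Gamma(v)+\frac1N(\Delta v)^2\Big)\dm
\end{equation}
for all $v,\varphi\in\V\cap L^\infty$ with $\Delta v,\Delta\varphi\in L^2$ and $\varphi\ge0$.

\paragraph{\em Smooth weighted manifolds.}
Let $(M,g)$ be a smooth Riemannian manifold without boundary, of dimension $n\le N$, and let $\mm=\mathrm e^{-V}\mathrm{vol}_g$ with $V$ smooth. Divergence and Laplacian refer to $\mm$, and
\[
\Ric_N=\Ric+\Hess V-\frac{\mathrm dV\otimes\mathrm dV}{N-n}.
\]
If $N=n$ we require $V$ to be constant and omit the last term. The \emph{defect} $e$ is the least nonnegative function such that $\Ric_N\ge(K-e)g$. We view the covariant derivative $\nabla Z$ of a vector field as an endomorphism, with Hilbert-Schmidt norm and antisymmetric part $\nabla^aZ$.

\begin{lemma}[Bochner identity for vector fields]\label{lem:bochner}
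Let $Z$ be a compactly supported $W^{1,2}$ vector field and $\varphi$ a Lipschitz function. Then
\begin{equation}\label{eq:id}
\int\varphi\big(\tr(\nabla Z\circ\nabla Z)+\Ric_\infty(Z,Z)\big)\dm=\int\Big(\varphi(\dv Z)^2+\la\nabla\varphi,Z\dv Z-\nabla_ZZ\ra\Big)\dm .
\end{equation}
If $|Z|\le L$ and $\varphi\ge0$, then for both choices $G=\frac1N(\dv Z)^2$ and $G=|\nabla|Z||^2$,
\begin{multline}\label{eq:ineq}
\int\Big(\varphi(\dv Z)^2+\la\nabla\varphi,Z\ra\dv Z-\frac12\la\nabla\varphi,\nabla|Z|^2\ra\Big)\dm\ \ge\ \int\varphi\big(K|Z|^2+G\big)\dm\\
-\int\Big(L^2\varphi e+2\varphi|\nabla^aZ|^2+2|\nabla\varphi||Z||\nabla^aZ|\Big)\dm .
\end{multline}
\end{lemma}

\begin{proof}
For smooth $Z$ one has
\[
\dv(\nabla_ZZ-Z\dv Z)=\tr(\nabla Z\circ\nabla Z)+\Ric_\infty(Z,Z)-(\dv Z)^2,
\]
so \eqref{eq:id} follows by integration and density. For \eqref{eq:ineq} we use
\[
\tr(\nabla Z\circ\nabla Z)=|\nabla Z|^2-2|\nabla^aZ|^2,\qquad \nabla_ZZ=\tfrac12\nabla|Z|^2+2(\nabla^aZ)Z,
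\]
together with $|\nabla Z|^2+\Ric_\infty(Z,Z)\ge G+\Ric_N(Z,Z)$. The last inequality is Cauchy-Schwarz for the first choice of $G$ and Kato's inequality for the second.
\end{proof}

\section{Interpolation estimates for a truncated problem}\label{sec:trunc}

In this section $M$ is a smooth weighted manifold and $\Omega\subset M$ is open and relatively compact. We fix $\eta\in C_c^\infty(\Omega)$ with $0\le\eta\le1$ and denote by $U$ the interior of $\{\eta=1\}$. If $M$ is closed we may take $\Omega=U=M$. Norms are taken on $\Omega$ with respect to $\mm$, unless another set is indicated.

\begin{theorem}[Approximation of a gradient by bounded fields]\label{thm:approx}
Let $v\in W^{1,2}(\Omega)$, and suppose that $\Lambda\ge1$ bounds each of
\[
|K|,\quad \mm(\Omega),\quad\|\nabla\eta\|_\infty,\quad\|v\|_\infty,\quad\|\Delta v\|_\infty,\quad\|\nabla v\|_2 .
\]
Let $L\ge3$ satisfy $L^2\int_\Omega e\dm\le1$. Then there exist a function $\rho$ and a $W^{1,2}$ vector field $Z$, with compact support in $\Omega$, such that
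\begin{gather}
|Z|\le\rho\le L,\qquad \|\rho\|_4+\|\nabla Z\|_2\le C,\label{eq:A1}\\
\big\||\nabla v|-\rho\big\|_{L^2(U)}\le C/L,\label{eq:A2}\\
\|Z-\nabla v\|_{L^2(U)}+\|\dv Z-\Delta v\|_{L^2(U)}+\|\nabla^aZ\|_{L^2(U)}\le C/\log L.\label{eq:A3}
\end{gather}
The constant $C$ depends only on $\Lambda$.
\end{theorem}

\begin{proof}
Below, $C$ denotes constants depending only on $\Lambda$.

\smallskip\noindent\emph{Step 1: the truncated problem.}
Fix $\delta\in(0,1)$ with $\delta\sup_\Omega e\le1$, and set
\[
a(r)=\delta+(1-\delta)\min\{1,L/r\},\qquad \Theta(x,p)=\int_0^{|p|}a(\eta(x)r)\,r\,\mathrm dr .
\]
The function $\Theta$ is uniformly convex in $p$. Since $a$ is nonincreasing,
\[
\tfrac12a(\eta|p|)|p|^2\le\Theta(x,p)\le\tfrac12|p|^2,
\]
with equalities when $\eta|p|\le L$. Put $f=v-\Delta v$ and consider, on $v+W_0^{1,2}(\Omega)$,
\[
\cF(z)=\frac12\int_\Omega\big(|\nabla z|^2+(z-f)^2\big)\dm,\qquad
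\cF_\Theta(z)=\int_\Omega\Big(\Theta(x,\nabla z)+\frac12(z-f)^2\Big)\dm .
\]
The minimizer of $\cF$ is $v$. Let $u$ be the minimizer of $\cF_\Theta$, and write
\[
w=|\nabla u|,\qquad W=a(\eta w)\nabla u,\qquad P=\eta\nabla u,\qquad Y=\eta W=a(|P|)P .
\]
Truncating $u$ at $\pm2\Lambda$ does not increase $\cF_\Theta$, so $|u|\le2\Lambda$. The Euler-Lagrange equation and the inequalities $\cF_\Theta(u)\le\cF_\Theta(v)\le\cF(v)\le C$ give
\begin{equation}\label{eq:basic}
\dv W=u-f,\qquad\|\dv W\|_\infty\le4\Lambda,\qquad\int_\Omega|W|w\dm\le C .
\end{equation}
In particular $\int|W|^2\dm\le C$ and $\delta\int w^2\dm\le C$.

\smallskip\noindent\emph{Step 2: the field $P$ is of class $W^{1,2}$.}
On compact subsets of $\{\eta>0\}$ the flux is Lipschitz and strongly monotone in $p$, and its Lipschitz constant in $x$ is $O(1+|p|)$. The method of difference quotients therefore gives $u\in W^{2,2}_{\rm loc}(\{\eta>0\})$.

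Let $H=\Hess u$. Let $A$ be the identity on $\{|P|\le L\}$. On $\{|P|>L\}$, let $A$ be the symmetric endomorphism equal to $\delta$ in the direction of $P$ and to $a(|P|)$ on its orthogonal complement. Thus $\delta\le A\le a(|P|)\le1$.

For $t>0$ put $\eta_t=(\eta-t)_+$. Since $r|a'(r)|\le1$, the chain rule gives
\[
\nabla(\eta_tW)=\eta_tAH+R_t,\qquad |R_t|\le2\Lambda w .
\]
Moreover $\tr(AHAH)=|A^{1/2}HA^{1/2}|^2\ge\delta^2|H|^2$, and $\dv(\eta_tW)$ is bounded in $L^2$ uniformly in $t$. Identity \eqref{eq:id} for $\eta_tW$, with $\varphi=1$, then bounds $\|\eta_tH\|_2$ uniformly in $t$. Hence $P\in W^{1,2}$. The size of this first bound will not matter.

\smallskip\noindent\emph{Step 3: a Sobolev bound below the threshold.}
Let $B=\nabla P=\eta H+\nabla u\otimes\mathrm d\eta$, with symmetric and antisymmetric parts $B^s$ and $B^a$. Then $|B^a|\le\Lambda w$. We have $\nabla Y=AB$ almost everywhere; on $\{|P|=L\}$ this holds because $\nabla|P|=0$ a.e.\ there. Therefore
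\[
\tr(\nabla Y\circ\nabla Y)=|A^{1/2}B^sA^{1/2}|^2-|A^{1/2}B^aA^{1/2}|^2\ \ge\ \mathbf 1_{\{|P|\le L\}}|B|^2-2\Lambda^2|W|^2 .
\]
By \eqref{eq:basic}, $\dv Y=\eta\dv W+\la\nabla\eta,W\ra$ has $L^2$ norm at most $C$. Since $|Y|\le|W|$ and $|Y|\le L+\delta w$,
\[
-\int\Ric_\infty(Y,Y)\dm\le\Lambda\int|W|^2\dm+2L^2\int_\Omega e\dm+2\delta^2\sup_\Omega e\int w^2\dm\le C .
\]
Set $\rho=\min\{|P|,L\}$. Identity \eqref{eq:id} for $Y$, with $\varphi=1$, now yields
\begin{equation}\label{eq:hess}
\int|\nabla\rho|^2\dm\le\int_{\{|P|\le L\}}|B|^2\dm\le C .
\end{equation}

\smallskip\noindent\emph{Step 4: interpolation.}
Put $\mathcal I=\int\rho^2|W|w\dm$, which is finite. Since $\rho\le|W|\le w$, both $\int\rho^4\dm$ and $\int\rho^2|W|^2\dm$ are at most $\mathcal I$. Testing the equation in \eqref{eq:basic} with $u\rho^2$ gives
\[
\mathcal I=-\int u\big(\rho^2\dv W+2\rho\la\nabla\rho,W\ra\big)\dm\le\|u\|_\infty\,\mathcal I^{1/2}\big(\|\dv W\|_2+2\|\nabla\rho\|_2\big).
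\]
Hence $\mathcal I\le C$ and $\|\rho\|_4\le C$. For $0<R\le L$, the set $E_R=\{|P|>R\}$ therefore satisfies
\begin{equation}\label{eq:tail}
\int_{E_R}|W|^2\dm\le\int_{E_R}|W|w\dm\le\frac C{R^2},\qquad\mm(E_R)\le\frac C{R^4}.
\end{equation}

\smallskip\noindent\emph{Step 5: comparison with $v$.}
Let $\chi=\min\{1,2-2\rho/L\}$ and $\tilde u=\chi u$. Since $1-\chi$ has compact support in $\Omega$, we have $\tilde u\in v+W^{1,2}_0(\Omega)$. By \eqref{eq:hess}, $\|\nabla\chi\|_2\le C/L$.

Outside $E_{L/2}$ we have $\tilde u=u$ and $\nabla\tilde u=\nabla u=W$ a.e., so the integrands of $\cF(\tilde u)$ and $\cF_\Theta(u)$ agree there. Where $\chi>0$ we have $W=\nabla u$, so $\chi^2w^2\le|W|w$ everywhere. By \eqref{eq:tail},
\begin{equation}\label{eq:bad}
\int_{E_{L/2}}\big(|\nabla\tilde u|^2+(\tilde u-f)^2\big)\dm\le2\int_{E_{L/2}}|W|w\dm+C\|\nabla\chi\|_2^2+C\mm(E_{L/2})\le\frac C{L^2}.
\end{equation}
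It follows that
\[
\tfrac12\|\tilde u-v\|^2_{W^{1,2}}=\cF(\tilde u)-\cF(v)\le\cF_\Theta(u)+CL^{-2}-\cF(v)\le CL^{-2}.
\]
By \eqref{eq:tail} and \eqref{eq:bad}, also $\|W-\nabla\tilde u\|_2+\|u-\tilde u\|_2\le C/L$. Since $\dv W-\Delta v=u-v$, we conclude that
\begin{equation}\label{eq:close}
\|W-\nabla v\|_2+\|\dv W-\Delta v\|_2\le C/L .
\end{equation}
On $U$ we have $0\le|W|-\rho\le\mathbf 1_{E_L}|W|$, so \eqref{eq:A2} follows from \eqref{eq:tail} and \eqref{eq:close}.

\smallskip\noindent\emph{Step 6: a logarithmic cutoff.}
Set
\[
\theta=\min\Big\{1,\ 2-\frac{2\log\rho}{\log L}\Big\},\qquad Z=\theta P .
\]
Thus $\theta=1$ outside $E_{\sqrt L}$, and $\theta=0$ where $|P|\ge L$. We have $|Z|\le\rho$ and
\[
\nabla Z=\theta B+P\otimes\mathrm d\theta,\qquad |P||\nabla\theta|\le\frac{2|\nabla\rho|}{\log L}.
\]
Together with \eqref{eq:hess} this proves \eqref{eq:A1}.

On $U$ the endomorphism $B$ is symmetric, $Z=\theta W$, and $W=P$ a.e.\ where $\nabla\theta\ne0$. Hence, on $U$,
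\[
|\nabla^aZ|\le|P||\nabla\theta|,\qquad|Z-W|\le\mathbf 1_{E_{\sqrt L}}|W|,\qquad|\dv Z-\dv W|\le4\Lambda\mathbf 1_{E_{\sqrt L}}+|P||\nabla\theta| .
\]
Now \eqref{eq:A3} follows from \eqref{eq:hess}, \eqref{eq:tail} and \eqref{eq:close}.
\end{proof}

\section{The Bakry-\'Emery condition under $L^1$ bounds}\label{sec:L1}

\subsection{Closed manifolds}

\begin{theorem}[Bochner inequality with an $L^1$ error]\label{thm:almost}
Let $M$ be a closed weighted manifold with $\mm(M)=1$ and $\int e\dm\le\eps$, where $0<\eps\le1/100$. Let $v$ and $\varphi\ge0$ be smooth, and suppose that $\Lambda\ge1$ bounds $|K|$ and the sup norms of $v,\Delta v,\varphi,\Delta\varphi$. Then \eqref{eq:almost} holds with $C$ depending only on $\Lambda$.
\end{theorem}

\begin{proof}
Note that $\|\nabla v\|_2,\|\nabla\varphi\|_2\le\Lambda$. We apply Theorem~\ref{thm:approx} with $\Omega=U=M$ and $L=\eps^{-1/4}$, both to $v$ and to $\varphi$. Let $Z$ be the field associated with $v$, and $\rho_\varphi$ the function associated with $\varphi$. By \eqref{eq:A1} and \eqref{eq:A2},
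\begin{equation}\label{eq:product}
\big\||\nabla\varphi||Z|\big\|_2\le\|\rho_\varphi\|_4\|Z\|_4+L\big\||\nabla\varphi|-\rho_\varphi\big\|_2\le C .
\end{equation}
Consider \eqref{eq:ineq} with $G=\frac1N(\dv Z)^2$. By \eqref{eq:A3} and \eqref{eq:product}, its last integral is at most $C\eps^{1/2}+C/\log L$. In the other integrals we write
\begin{gather*}
-\int\la\nabla\varphi,\nabla|Z|^2\ra\dm=\int|Z|^2\Delta\varphi\dm,\\
\la\nabla\varphi,Z\ra\dv Z-\la\nabla\varphi,\nabla v\ra\Delta v=\la\nabla\varphi,Z\ra(\dv Z-\Delta v)+\la\nabla\varphi,Z-\nabla v\ra\Delta v .
\end{gather*}
By \eqref{eq:A3} and \eqref{eq:product} again, we may replace $Z$ by $\nabla v$ and $\dv Z$ by $\Delta v$ at a cost $C/\log L$. We obtain \eqref{eq:BE2} up to an error $C/|\log\eps|$. For smooth functions the left side of \eqref{eq:BE2} equals $\int\varphi\,\Gamma_2(v)\dm$.
\end{proof}

For the rest of this section we assume that, for some $q>2$ and $S<\infty$,
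\begin{equation}\label{eq:sob}
\Big\|f-\int f\dm\Big\|_q\le S\|\nabla f\|_2\qquad\text{for every }f\in C^\infty(M),\qquad \mm(M)=1 .
\end{equation}
Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $-\Delta$, with orthonormal eigenfunctions $\phi_0=1,\phi_1,\dots$. Then $\lambda_1\ge S^{-2}$. Moreover \cite[\S2.4]{Da}, there are $C_0$ and $\alpha\ge1$, depending only on $q$ and $S$, such that $\|\sfP_t\|_{L^2\to L^\infty}\le C_0t^{-\alpha}$ for $t\le1$. Equivalently,
\begin{equation}\label{eq:ultra}
\sum_k\mathrm e^{-2\lambda_kt}\phi_k(x)^2\le C_0^2t^{-2\alpha}\qquad(x\in M,\ 0<t\le1).
\end{equation}
Taking $t=(1+\lambda_k)^{-1}$, and integrating in $x$ for the second bound, we get
\begin{equation}\label{eq:eig}
\|\phi_k\|_\infty\le 3C_0(1+\lambda_k)^\alpha,\qquad k+1\le9C_0^2(1+\lambda_k)^{2\alpha}.
\end{equation}

\begin{corollary}[Lichnerowicz bound]
Let $K>0$ and $1<N<\infty$. Under \eqref{eq:sob} and $\int e\dm\le\eps\le1/100$,
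\[
\lambda_1\ge\frac{NK}{N-1}-\frac{C(K,N,q,S)}{|\log\eps|}.
\]
\end{corollary}

\begin{proof}
We may assume $\lambda_1\le NK/(N-1)$. By \eqref{eq:eig}, Theorem~\ref{thm:almost} applies to $v=\phi_1$ and $\varphi=1$. It gives $(1-1/N)\lambda_1^2\ge K\lambda_1-C/|\log\eps|$. Divide by $\lambda_1\ge S^{-2}$.
\end{proof}

\subsection{Spectral limits}

\begin{theorem}[Limits under vanishing $L^1$ defect]\label{thm:limit}
Let $(M_i,g_i,\mm_i)$ be closed weighted manifolds of dimension at most $N$. Assume that they satisfy \eqref{eq:sob} with the same $q,S$, and that $\int e_i\dm_i\to0$.

Then there is a compact $\RCD^*(K,N)$ space $(X,\sfd,\mm)$ with $\mm(X)=1$, having an orthonormal basis of eigenfunctions $(x_k)_{k\in J}$ with eigenvalues $\lambda_k$, such that along a subsequence:
\begin{itemize}
\item[(i)] $\lambda_k^i\to\lambda_k$ for $k\in J$, and $\lambda_k^i\to\infty$ for $k\notin J$;
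\item[(ii)] the joint law of $(\phi_k^i)_{k\in J}$ under $\mm_i$ converges weakly to that of $(x_k)_{k\in J}$ under $\mm$.
\end{itemize}
Here $J=\{0,1,2,\dots\}$, unless $X$ is a point.
\end{theorem}

\begin{proof}
\emph{Step 1: the limit form.}
We pass to subsequences without further mention. Let $\lambda_k=\lim_i\lambda_k^i\in[0,\infty]$ and $J=\{k:\lambda_k<\infty\}$. By \eqref{eq:eig}, the maps $\Phi_i=(\phi_k^i)_{k\in J}$ take values in a fixed compact product of intervals $Q$. Let $\mm$ be the weak limit of $(\Phi_i)_\sharp\mm_i$, let $X=\supp\mm$, and let $x_k$ be the coordinate functions. They are orthonormal in $L^2(\mm)$.

For $k\in J$, Theorem~\ref{thm:approx} with $L_i\to\infty$ writes $|\nabla\phi_k^i|$ as the sum of a sequence bounded in $L^4$ and a sequence tending to $0$ in $L^2$. Consequently
\begin{equation}\label{eq:gamma}
(\Phi_i)_\sharp\big(\la\nabla\phi_k^i,\nabla\phi_l^i\ra\mm_i\big)\rightharpoonup\gamma_{kl}\,\mm,\qquad\text{with }\gamma_{kl}\in L^2(\mm),
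\end{equation}
and the matrix $(\gamma_{kl})$ is nonnegative.

Let $\mathscr C$ be the algebra of smooth functions of finitely many coordinates. For $F\in\mathscr C$ the energies of $F\circ\Phi_i$ are bounded. Hence the squares of its Fourier coefficients of index $k>k_0$ sum to at most $C_F/\lambda^i_{k_0+1}$. Parseval's identity therefore passes to the limit, and $(x_k)$ is a basis of $L^2(\mm)$. Let $\Delta$ be the selfadjoint operator with $\Delta x_k=-\lambda_kx_k$, and let $\cE$ be its form.

Test the chain rule for $\Delta_i(F\circ\Phi_i)$ against each $\phi_j^i$, $j\in J$, and use \eqref{eq:gamma}. This shows that $F\in D(\Delta)$ and
\[
\Delta F=-\sum_k\lambda_kx_k\,\partial_kF+\sum_{k,l}\gamma_{kl}\,\partial_k\partial_lF .
\]
It follows that $\cE(F,F')=\int\sum\gamma_{kl}\,\partial_kF\,\partial_lF'\dm$ on $\mathscr C$. The algebra $\mathscr C$ is a core, since it contains the eigenfunctions, and it is dense in $C(X)$. Thus $\cE$ is a regular, strongly local Dirichlet form \cite[\S3.1]{FOT}, with carr\'e du champ determined by $\Gamma(x_k,x_l)=\gamma_{kl}$. It preserves mass because $x_0=1$.

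Every point of $X$ is a limit of points of $\Phi_i(M_i)$, so \eqref{eq:ultra} and \eqref{eq:eig} hold on $X$. In particular, for $t>0$, both $\sfP_t$ and $\Delta\sfP_t$ are compact operators from $L^2(\mm)$ to $C(X)$.

\smallskip\noindent\emph{Step 2: the condition $\BE(K,N)$.}
Let $v=\sum c_kx_k$ be a finite sum and put $v_i=\sum c_k\phi_k^i$. Let $\psi\in C(Q)$ be nonnegative, let $t>0$, and put
\[
\varphi=\sfP_t\psi,\qquad\varphi_i=\sfP_t^i(\psi\circ\Phi_i)\ge0 .
\]
By \eqref{eq:eig}, the eigenfunction expansions of $\varphi_i$ and $\Delta_i\varphi_i$ converge in sup norm, uniformly in $i$. Their coefficients converge to those of $\varphi$ and $\Delta\varphi$ for $k\in J$, and the terms with $k\notin J$ tend to zero.

Theorem~\ref{thm:almost} gives \eqref{eq:BE} for $(v_i,\varphi_i)$ up to an error that tends to $0$. By \eqref{eq:gamma} each term passes to the limit, so \eqref{eq:BE} holds for $(v,\varphi)$. By density it holds for every $v\in D_\V(\Delta)$, and for $\varphi=\sfP_t\psi$ with any nonnegative $\psi\in L^2$.

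If $\psi\in D_{L^\infty}(\Delta)$, then $\sfP_t\psi\to\psi$ and $\Delta\sfP_t\psi\to\Delta\psi$ weakly$^*$ in $L^\infty$ as $t\downarrow0$. This proves $\BE(K,N)$.

\smallskip\noindent\emph{Step 3: the intrinsic distance.}
Let $f\in\V$ with $\Gamma(f)\le1$. Put $p=8\alpha$ and $r=p/(p-1)\in(1,2)$. Take $h\in L^\infty$ with $\inf h>0$, and write $h_s=\sfP_sh$. We have
\[
\frac{\mathrm d}{\mathrm ds}\int h_s^r\dm=-r(r-1)\int h_s^{r-2}\Gamma(h_s)\dm,\qquad \int h_s^{2-r}\dm\le\|h\|_r^{2-r}.
\]
The Cauchy-Schwarz inequality then gives
\[
\Big|\int(f-\sfP_tf)h\dm\Big|\le\int_0^t\!\!\int\Gamma(h_s)^{1/2}\dm\,\mathrm ds\le C_p\sqrt t\,\|h\|_r .
\]
By duality, $\|f-\sfP_tf\|_p\le C_p\sqrt t$.

Interpolation gives $\|\sfP_t\|_{L^p\to L^\infty}\le Ct^{-2\alpha/p}=Ct^{-1/4}$, so $\|\sfP_{2t}f-\sfP_tf\|_\infty\le Ct^{1/4}$. Summing over dyadic times, we find that $f$ has a continuous representative and that $\|\sfP_tf-f\|_\infty\le Ct^{1/4}$ for $t\le1$.

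The set $\{f\in\V:\Gamma(f)\le1,\ \int f\dm=0\}$ is bounded in $L^2$, by the spectral gap. Since $\sfP_t:L^2\to C(X)$ is compact, the last estimate shows that this set is precompact in $C(X)$. Therefore $\sfd=\sfd_\cE$ is finite and continuous on $X\times X$.

By \eqref{eq:grad}, $\mathrm e^{-2\lambda_k}\Gamma(x_k)\le\mathrm e^{-2K}\sfP_1\gamma_{kk}\in L^\infty$. So the coordinates are $\sfd$-Lipschitz, and $\sfd$ separates points. As $X$ is compact, $\sfd$ induces its topology and is complete. Theorem~\ref{thm:quote} now applies. Finally, an $\RCD^*(K,N)$ space is connected, so $J$ is finite only when $X$ is a point.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
(a) The exponent $1$ cannot be lowered. Take a closed surface that is smooth except for one flat cone point of angle greater than $2\pi$, and round off the cone at scale $r$. The resulting metrics are uniformly bi-Lipschitz to a fixed one, and for suitable $K$ and every $p<1$ one has $\int e^p\dm=O(r^{2-2p})$. The limit form is that of the conical surface. It has non-Lipschitz harmonic functions near the vertex, so it satisfies no condition $\BE(K',\infty)$.

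(b) The Riemannian distances need not converge to $\sfd$. On a flat torus of dimension $n\ge4$, multiply the metric by a conformal factor that varies at scale $r$, equals $1/4$ along a closed geodesic, and equals $1$ outside its $r$-neighbourhood. Then $\int e\dm=O(r^{n-3})$ for $K=0$, and the spectral limit is the flat torus. Yet the geodesic has half of its flat length for every $r$.
\end{remark}

\section{Geroch-Traschen metrics}\label{sec:GT}

\subsection{Distributional curvature and smoothing}

Let $M$ be a connected smooth manifold without boundary, of dimension $n\le N$. We fix a Riemannian metric $g$ satisfying \eqref{eq:GT} and a weight $V\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$, constant if $N=n$. We set $\mm=\mathrm e^{-V}\mathrm{vol}_g$ and
\[
\sfd_g(x,y)=\sup\{f(x)-f(y):f\text{ locally Lipschitz},\ |\nabla f|_g\le1\text{ a.e.}\}.
\]
In charts, $\sfd_g$ is locally bi-Lipschitz to the Euclidean distance. We say that $g$ is \emph{complete} if closed $\sfd_g$-balls are compact. For continuous $g$ these are the usual notions.

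Put $\Xi=(g,V)$. In a chart, the tensor $T=\Ric_N-Kg$ has the form
\begin{equation}\label{eq:T}
T(\Xi)=\partial\big(\mathcal A(\Xi)\,\partial\Xi\big)+\mathcal B(\Xi)(\partial\Xi,\partial\Xi)-Kg,
\end{equation}
where $\mathcal A$ and $\mathcal B$ are smooth functions of a positive matrix and a real number. So $T$ is the sum of an $L^1_{\rm loc}$ term and first derivatives of $L^2_{\rm loc}$ terms. It therefore acts on compactly supported functions in $W^{1,2}\cap L^\infty$, and this action is continuous along uniformly bounded sequences that converge in $W^{1,2}$ and have a common compact support.

\begin{definition}[Distributional Ricci bound]
We say that $\Ric_N\ge Kg$ in distributions if, in every chart and for every $\xi\in\R^n$, the distribution $T_{ab}\xi^a\xi^b$ is nonnegative.
\end{definition}

Equivalently, $T$ is a measure with values in nonnegative matrices. This is the same as asking that $T(Z,Z)\ge0$ for every smooth vector field $Z$.

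\begin{lemma}[Smoothing]\label{lem:smooth}
Let $\Omega$ be a relatively compact open subset of a chart, and let $\Xi_j=(g_j,V_j)=\Xi*\kappa_j$, where $\kappa_j$ are standard mollifiers at scales $r_j\downarrow0$. If $\Ric_N\ge Kg$ in distributions, then the defects of $(g_j,V_j)$ satisfy $\int_\Omega e_j\dm_j\to0$.
\end{lemma}

\begin{proof}
The matrix $T(\Xi)*\kappa_j$ is nonnegative, and the $g_j$ are uniformly elliptic on $\Omega$. So it suffices to show that $T(\Xi_j)-T(\Xi)*\kappa_j\to0$ in $L^1(\Omega)$. For the last two terms of \eqref{eq:T} this holds because $\Xi_j\to\Xi$ boundedly a.e.\ and in $W^{1,2}$.

For the first term, write $\mathsf A=\mathcal A(\Xi)$, $\mathsf A_j=\mathcal A(\Xi_j)$, $\mathsf F=\partial\Xi$ and $\mathsf F_j=\mathsf F*\kappa_j$. The difference to be estimated is
\[
\partial\big(\mathsf A\mathsf F_j-(\mathsf A\mathsf F)*\kappa_j\big)+(\partial\mathsf A_j-\partial\mathsf A)\mathsf F_j+(\mathsf A_j-\mathsf A)\,\partial\mathsf F_j .
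\]
The first summand equals
\[
(\partial\mathsf A)\mathsf F_j+\int\big(\mathsf A(x)-\mathsf A(y)\big)\mathsf F(y)\,\partial\kappa_j(x-y)\,\mathrm dy .
\]
As a bilinear function of $(\mathsf A,\mathsf F)$, it is bounded from $W^{1,2}\times L^2$ to $L^1$ uniformly in $j$. It tends to $0$ for smooth pairs, and hence for all pairs.

The second summand tends to $0$ in $L^1$ because $\mathsf A_j\to\mathsf A$ in $W^{1,2}$. The third does so because $\|\mathsf A_j-\mathsf A\|_2\le Cr_j$ and $r_j\|\partial\mathsf F_j\|_2\to0$.
\end{proof}

From now on $\Delta$ is the weak Laplacian of $(g,\mm)$.

\begin{proposition}[Local regularity and Bochner inequality]\label{prop:local}
Assume $\Ric_N\ge Kg$ in distributions. Let $v\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$ with $\Delta v\in L^\infty_{\rm loc}$. Then $\sigma=|\nabla v|_g$ belongs to $W^{1,2}_{\rm loc}\cap L^4_{\rm loc}$. For every compactly supported Lipschitz $\varphi\ge0$, and for both $G=\frac1N(\Delta v)^2$ and $G=|\nabla\sigma|^2$,
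\begin{equation}\label{eq:local}
\int\Big(\varphi(\Delta v)^2+\Delta v\,\la\nabla v,\nabla\varphi\ra-\sigma\la\nabla\sigma,\nabla\varphi\ra\Big)\dm\ge\int\varphi\big(K\sigma^2+G\big)\dm .
\end{equation}
\end{proposition}

\begin{proof}
The inequality is linear in $\varphi$. By a partition of unity we may assume that $\supp\varphi\subset U$, where $\Omega$ is a coordinate ball as in Lemma~\ref{lem:smooth} and $\eta$, $U$ are as in Section~\ref{sec:trunc}.

Put $f=v-\Delta v$, and let $v_j\in v+W_0^{1,2}(\Omega)$ solve $v_j-\Delta_jv_j=f$ for the data $(g_j,V_j)$. By the maximum principle, $v_j$ and $\Delta_jv_j$ are uniformly bounded. The coefficients are uniformly elliptic and converge boundedly a.e. Testing the two equations with $v_j-v$ therefore gives $v_j\to v$ in $W^{1,2}(\Omega)$, and then $\Delta_jv_j\to\Delta v$ in $L^2(\Omega)$.

By Lemma~\ref{lem:smooth} we can choose $L_j\to\infty$ with $L_j^2\int_\Omega e_j\dm_j\to0$. Theorem~\ref{thm:approx} applies to $v_j$ with $\Lambda$ independent of $j$. It provides fields $Z_j$ with $|Z_j|_{g_j}\le L_j$ and
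\[
Z_j\to\nabla v,\qquad\dv_jZ_j\to\Delta v,\qquad\nabla^aZ_j\to0\qquad\text{in }L^2(U).
\]
The functions $\sigma_j=|Z_j|_{g_j}$ are bounded in $W^{1,2}\cap L^4$ and converge to $\sigma$ in $L^2(U)$. Thus $\sigma\in W^{1,2}(U)\cap L^4(U)$, and $\partial\sigma_j\rightharpoonup\partial\sigma$ in $L^2(U)$.

Now write \eqref{eq:ineq} for $Z_j$. Its last integral tends to $0$. Its left side converges to the left side of \eqref{eq:local}, because each term is a product of a strongly and a weakly convergent factor in $L^2$, with coefficients converging boundedly a.e. The remaining terms converge or are weakly lower semicontinuous.
\end{proof}

\subsection{The equivalence}

Assume that $g$ is complete, and consider
\[
\cE(f)=\int|\nabla f|_g^2\dm,\qquad\V=\{f\in W^{1,2}_{\rm loc}:f,\ |\nabla f|_g\in L^2(\mm)\}.
\]
Distance functions satisfy $|\nabla\sfd_g(o,\cdot)|_g\le1$ a.e.\ \cite{St1}. Fix $o\in M$. For $R\ge1$ the cutoffs
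\[
\zeta_R=\min\big\{1,\ (2-\sfd_g(o,\cdot)/R)_+\big\}
\]
have compact support, satisfy $|\nabla\zeta_R|\le1/R$, and increase to $1$. Hence $C_c^\infty(M)$ is dense in $\V$, and $\cE$ is a regular strongly local Dirichlet form. Testing with the functions $(R-\sfd_g(x,\cdot))_+$ shows that $\sfd_\cE=\sfd_g$.

\begin{theorem}[Equivalence of distributional and synthetic bounds]\label{thm:GT}
Let $g$ be a complete metric satisfying \eqref{eq:GT}, let $V\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$, and let $N\in[n,\infty]$, with $V$ constant if $N=n$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Ric_N\ge Kg$ in distributions;
\item[(b)] $(M,\sfd_g,\mm)$ is an $\RCD^*(K,N)$ space and its Cheeger energy is $\cE$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of (a)$\Rightarrow$(b)]
Let $v\in D_\V(\Delta)\cap D_{L^\infty}(\Delta)$, and set
\[
\sigma=|\nabla v|,\qquad h=-\la\nabla v,\nabla\Delta v\ra-K\sigma^2\in L^1(\mm).
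\]
After an integration by parts, \eqref{eq:local} reads
\begin{equation}\label{eq:local2}
\int\big(\psi\,G+\sigma\la\nabla\sigma,\nabla\psi\ra\big)\dm\le\int\psi h\dm .
\end{equation}
Since $\sigma\nabla\sigma\in L^{4/3}_{\rm loc}$, mollification extends this to all nonnegative, compactly supported $\psi\in W^{1,4}\cap L^\infty$.

\smallskip\noindent\emph{Global bounds.}
Taking $G=|\nabla\sigma|^2$ and $\psi=\zeta_R^2$ gives
\[
\|\zeta_R\nabla\sigma\|_2^2\le\|h\|_1+\frac2R\|\sigma\|_2\|\zeta_R\nabla\sigma\|_2,
\]
so $\sigma\in\V$. Next let $\sigma_k=\min\{\sigma,k\}$ and $\mathcal I=\int\zeta_R^2\sigma_k^2\sigma^2\dm$. Testing $\Delta v$ against $v\zeta_R^2\sigma_k^2$ gives
\[
\mathcal I\le\|v\|_\infty\,\mathcal I^{1/2}\big(\|\Delta v\|_2+2\|\nabla\sigma\|_2+2\|\sigma\|_2/R\big).
\]
Letting $k,R\to\infty$, we get $\sigma\in L^4(\mm)$.

\smallskip\noindent\emph{The condition $\BE(K,N)$.}
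Let $\varphi\in D_{L^\infty}(\Delta)$ be nonnegative. By Proposition~\ref{prop:local}, $|\nabla\varphi|\in L^4_{\rm loc}$, so $\psi=\varphi\zeta_R$ is admissible in \eqref{eq:local2}. Also $\sigma^2\zeta_R\in W^{1,4/3}$ can be used to test $\Delta\varphi$. Therefore
\[
-\int\sigma\la\nabla\sigma,\nabla(\varphi\zeta_R)\ra\dm=\frac12\int\zeta_R\,\sigma^2\Delta\varphi\dm+\int\Big\la\nabla\zeta_R,\ \frac12\sigma^2\nabla\varphi-\varphi\sigma\nabla\sigma\Big\ra\dm .
\]
By the global bounds, the last integral is $O(1/R)$. Letting $R\to\infty$ in \eqref{eq:local2}, with $G=\frac1N(\Delta v)^2$, we obtain \eqref{eq:BE}. Thus $\cE$ satisfies $\BE(K,N)$.

\smallskip\noindent\emph{Conservation of mass.}
For $\psi\in C_c^\infty(M)$, estimate \eqref{eq:grad} gives
\[
\Big|\int\psi\,(\zeta_R-\sfP_t\zeta_R)\dm\Big|=\Big|\int_0^t\cE(\psi,\sfP_s\zeta_R)\,\mathrm ds\Big|\le\frac{t\,\mathrm e^{|K|t}}R\int|\nabla\psi|\dm .
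\]
Letting $R\to\infty$ yields $\sfP_t1=1$.

Finally, a function $f\in\V$ with $\Gamma(f)\le1$ has a representative that is locally Lipschitz in charts. All the hypotheses of Theorem~\ref{thm:quote} hold, and (b) follows.
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(a)]
Work in a chart, with $\mm=\omega\,\mathrm dx$, and define the distributions $S^{ab}=\omega\,g^{ac}g^{bd}T_{cd}$. They are well defined because $\omega$ and $g^{-1}$ lie in $W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$.

If $f,\varphi\in C_c^\infty$, then $\Delta f,\Delta\varphi\in L^2$, so \eqref{eq:BE2} holds for them when $\varphi\ge0$. Identity \eqref{eq:id} remains valid for $Z=\nabla f\in W^{1,2}\cap L^\infty$, with the curvature term read as a distribution. Indeed, one mollifies $g$, $V$ and $Z$ and passes to the limit using \eqref{eq:T}. Combining the two, we find that for every smooth $f$
\begin{equation}\label{eq:S}
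S^{ab}\partial_af\,\partial_bf+\omega\,q_f\ge0,\qquad q_f=|\Hess f|^2+\frac{\la\nabla V,\nabla f\ra^2}{N-n}-\frac{(\Delta f)^2}N\in L^1_{\rm loc}.
\end{equation}
The middle term of $q_f$ is absent if $N=n$ or $N=\infty$.

Taking $f$ linear and polarizing, we see that the $S^{ab}$ are Radon measures whose singular part is a nonnegative matrix. Let $s^{ab}$ be the density of the absolutely continuous part. At almost every point $x$, inequality \eqref{eq:S} gives
\[
s^{ab}\partial_af\,\partial_bf+\omega\,q_f\ge0
\]
simultaneously for all quadratic polynomials $f$ with rational coefficients. By continuity in the coefficients, it holds at $x$ for all quadratic polynomials.

Given any value of $\mathrm df(x)$, we choose the second derivatives of $f$ so that $\Hess f=c\,g$ at $x$. Here $c=-\la\nabla V,\nabla f\ra/(N-n)$ if $n<N<\infty$, and $c=0$ otherwise. Then $q_f(x)=0$, so the matrix $s(x)$ is nonnegative.

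Hence $S$ is a measure with values in nonnegative matrices, and $\la S^{ab},\varphi\beta_a\beta_b\ra\ge0$ for smooth $\beta$ and smooth compactly supported $\varphi\ge0$. By mollification this extends to $\beta\in W^{1,2}_{\rm loc}\cap L^\infty_{\rm loc}$. The choice $\beta_a=\omega^{-1/2}g_{ab}\xi^b$ gives $T_{ab}\xi^a\xi^b\ge0$.
\end{proof}

\begin{remark}[On the Cheeger energy]
For continuous $g$, the Cheeger energy of $(M,\sfd_g,\mm)$ is always $\cE$. For discontinuous coefficients the intrinsic distance does not determine the form \cite{St2}, which is why the identification appears in (b). In the implication (a)$\Rightarrow$(b) it is a conclusion: the distributional curvature bound alone makes the space infinitesimally Hilbertian, with the expected energy.
\end{remark}

\end{document}
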